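\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TmRn}{{\T^m\times\R^n}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\1}{\mathbf 1}
\newcommand{\sD}{\mathsf D}
\newcommand{\sH}{\mathsf H}
\newcommand{\sI}{\mathsf I}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\begin{document}

\title[Sharp smoothing estimates on product spaces]
{Sharp smoothing estimates for Schr\"odinger equations on product spaces $\T^m\times\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $m,n\ge1$ and $2<p<\infty$. We prove that
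$$\|e^{it\Delta}f\|_{L^p(\TmRn\times[0,1])}\le C\|f\|_{W^{\alpha,p}(\TmRn)}$$
holds if and only if $\alpha>0$ and $\alpha\ge(m+2n)(1/2-1/p)-2/p$. This answers a question of Chen, Guo, Shen and Yan in all dimensions and includes the endpoint regularity. The main step is a family of inequalities for the paraboloid which lie between decoupling and the reverse square function estimate.
\end{abstract}
\maketitle

\section{Introduction}

Let $u=e^{it\Delta}f$ solve the Schr\"odinger equation
\begin{equation}\label{eq}
i\partial_tu+\Delta u=0,\qquad u(\cdot,0)=f,
\end{equation}
on $\R^n$, and let $2<p<\infty$. At a fixed time the solution may lose $2n(1/2-1/p)$ derivatives in $L^p$, and no more \cite{Mi}. The local smoothing conjecture says that averaging in time recovers almost $2/p$ of them when $p>2+2/n$. Rogers \cite{Ro} deduced this from the restriction conjecture, and Rogers and Seeger \cite{RS} obtained the endpoint regularity for $p>2+4/(n+1)$. A recent manuscript of OpenAI \cite{OAI} gives a proof of local smoothing for the wave equation in all dimensions, and hence of both conjectures. Temur \cite{Te} derived from it the reverse square function estimate for the paraboloid.

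This article concerns \eqref{eq} on $\TmRn$, $m,n\ge1$, and the estimate
\begin{equation}\label{LS}
\|e^{it\Delta}f\|_{L^p(\TmRn\times[0,1])}\le C\|f\|_{W^{\alpha,p}(\TmRn)}.
\end{equation}
Put
$$\alpha(p)=(m+2n)\Big(\frac12-\frac1p\Big)-\frac2p,\qquad p_c=2+\frac4{m+2n},$$
so that $\alpha(p_c)=0$. Using Barron's Strichartz estimates \cite{B}, Chen, Guo, Shen and Yan \cite{CGSY} proved \eqref{LS} for $p\ge2+4/(m+n)$ and $\alpha>\alpha(p)$. They noted that $\alpha=\alpha(p)$ is allowed if $p>2+4/m$, and asked whether their range extends to $p>p_c$. Sun and Tan \cite{ST} adapted the method of Wang and Wu \cite{WW} and obtained \eqref{LS} for $\alpha>\alpha(p)$ and
$$p\ge2+\frac4{m+2}\ \ (n=1),\quad p\ge2+\frac4{m+7/2}\ \ (n=2),\quad
p\ge2+\frac4{m+\frac{11n^2+54n}{7n+36}}\ \ (n\ge3).$$
This is the full range only when $n=1$. Our first result gives the full range in all dimensions, with the endpoint regularity.

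\begin{theorem}\label{th1}
Let $m,n\ge1$. If $p_c<p<\infty$, then \eqref{LS} holds with $\alpha=\alpha(p)$. If $2<p\le p_c$, then \eqref{LS} holds for every $\alpha>0$.
\end{theorem}

Theorem~\ref{th1} rests on our second result, which is Euclidean. Let $N=d+1$ and fix $A\ge1$. A \emph{family at scale $R$} consists of functions $F_v\in L^2(\R^{d+1})$, indexed by points $v$ of the unit ball of $\R^d$, at most $A$ of which lie in any ball of radius $1/R$, such that
$$\operatorname{supp}\widehat{F_v}\subset\big\{(\xi,\tau):|\xi-v|\le A/R,\ |\tau+v\cdot\xi-|v|^2/2|\le A/R^2\big\}.$$
Let $\phi_{v,R}$ be the probability density proportional to $(1+|z-tv|/R+|t|/R^2)^{-10N}$. Set $F=\sum_vF_v$ and $\mathcal SF=(\sum_v|F_v|^2*\phi_{v,R})^{1/2}$.

\begin{theorem}\label{th2}
Let $1\le n\le d$ and $\varepsilon>0$. For every family at scale $R\ge1$,
$$\int|F|^{2+\frac4{d+n}}\le C_\varepsilon R^\varepsilon
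\Big(\int(\mathcal SF)^2\Big)^{\frac{d-n}{d+n}}\Big(\int(\mathcal SF)^{2+\frac2n}\Big)^{\frac{2n}{d+n}}.$$
\end{theorem}

The case $n=d$ is a form of the estimate in \cite{Te}, and the formal limit $n\to0$ is a form of refined decoupling \cite{GIOW}. The intermediate cases appear to be new. We use $d=m+n$: for a solution on $\TmRn$ the square function does not depend on the periodic variable, and so it can be estimated in $L^{2+2/n}$.

Theorem~\ref{th1} cannot be improved, by the following proposition. Its second condition is due to \cite{CGSY}, and the first comes from the classical Besicovitch example, used as in \cite{Fe}.

\begin{proposition}\label{prop:nec}
If $2<p<\infty$ and \eqref{LS} holds, then $\alpha>0$ and $\alpha\ge\alpha(p)$.
\end{proposition}

To prove Theorem~\ref{th2}, we majorize a power of $|F|$ by a weight built from quaternionic plurisubharmonic functions. The idea of adding two auxiliary dimensions to each real variable and using the quaternionic Monge--Amp\`ere operator comes from \cite{OAI}, as described in \cite{Te}. We use no theorem from those papers. What we need is proved from Alesker's results \cite{Al1,Al2}, by arguments modelled on those of Bedford and Taylor \cite{BT}. The main new ingredient is a Loomis--Whitney inequality for these weights (Proposition~\ref{LW}). We insert it into a broad--narrow argument based on \cite{BCT,BG,BD,Gu}. The endpoint is then reached by the methods of Tao \cite{Ta} and of Rogers and Seeger \cite{RS}.

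The weights are constructed in Section~\ref{sec2}. Section~\ref{sec3} deduces Theorem~\ref{th1} from Theorem~\ref{th2}, which is proved in Section~\ref{sec4}. Section~\ref{sec5} treats sharpness.

\medskip\noindent{\bf Notation.}
Throughout, $R$ is large. We write $X\lesssim Y$ if $X\le CY$ with $C$ independent of $R$ and of the functions, and $X\lessapprox Y$ if $X\le C_\varepsilon R^\varepsilon Y$ for every $\varepsilon>0$. A constant $C$ in an exponent depends only on the dimensions. We put $\langle w\rangle=1+|w|$, and $\avg_Q$ is the average over $Q$. Points of $\R^N=\R^d\times\R$ are written $w=(z,t)$.

\section{Preliminaries}\label{sec2}

\subsection{Plurisubharmonic functions}
A continuous real function on an open subset of $\mathbb H^N$ is \emph{plurisubharmonic} (psh) if it is subharmonic on every affine right quaternionic line. Such functions are subharmonic. The class is preserved by sums, maxima, mollification, translations and real linear changes of variables, and it contains the continuous subharmonic functions of one quaternionic coordinate. We use the following results of Alesker \cite{Al1,Al2}.
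\begin{itemize}
\item[(A1)] For smooth functions, let $D(u_1,\dots,u_N)$ be the mixed Moore determinant of their quaternionic Hessians. It is multilinear, and nonnegative if all $u_j$ are psh. The integral $\int u_0D(u_1,\dots,u_N)$ is symmetric in $u_0,\dots,u_N$ if one of them has compact support. Put $\MA(u)=D(u,\dots,u)$. If $u=\sum_iu_i(\zeta_i)$, then $\MA(u)=\prod_i\Delta u_i$.
\item[(A2)] $\MA$ extends to a local operator from continuous psh functions to nonnegative measures, which is weakly continuous under locally uniform convergence.
\item[(A3)] If $u$ is continuous and psh near a closed ball, there is a continuous $\tilde u\ge u$ on the ball, equal to $u$ on the boundary, which is psh with $\MA(\tilde u)=0$ inside.
\end{itemize}

Let $\mathcal P$ be the class of continuous psh functions on $\mathbb H^N$ which do not depend on the last real component of any quaternionic coordinate. We regard them as functions of $\zeta\in\R^{3N}$, where $\zeta_i=(w_i,\pi_i)\in\R\times\R^2$, and we identify $\R^N$ with $\{\pi=0\}$. By translation invariance, $\MA(u)$ is a measure on $\R^{3N}$ times Lebesgue measure in the omitted variables. We drop the latter factor. The symmetry in (A1) persists on $\R^{3N}$, as one sees by inserting a cutoff in the omitted variables.

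Suppose $u_1,u_2\in\mathcal P$ agree off a compact set, and $v\in\mathcal P$. For smooth functions, (A1) shows that $\int v(\MA(u_1)-\MA(u_2))$ is a sum of $N$ terms $\int(u_1-u_2)D(v,u_1,\dots,u_1,u_2,\dots,u_2)$. By mollification and (A2), we have in general
\begin{equation}\label{ibp}
\int\big(\MA(u_1)-\MA(u_2)\big)=0,\qquad
\int v\big(\MA(u_1)-\MA(u_2)\big)\ge0\quad\text{if }u_1\ge u_2.
\end{equation}

\begin{lemma}\label{lem:MA}
Let $u\in\mathcal P$.

(i) If $-1\le u\le0$, $v\in\mathcal P$, $v\le0$, and $B$ is a ball of radius $r$, then $\int_B|v|\MA(u)\le C_r\inf_B|v|$.

(ii) Let $\beta>0$ and $0<2\delta\le\rho$. Suppose that $\{u<-\beta\}\subset B(0,\rho)$, and that $u<-2\beta$ whenever $w\in Y\subset\R^N$ and $\max_i|\pi_i|\le\delta$. Then
$$\beta^N|Y|\lesssim\big(\log(\rho/\delta)\big)^N\int_{\{u<-\beta\}}\MA(u).$$
\end{lemma}

\begin{proof}
(i) Let $B=B(0,r)$, $u_2=|\zeta|^2-r^2-2$ and $u_1=\max(u,u_2)$. Then $u_1=u$ near $B$ and $u_1=u_2$ off $B(0,r+2)$. By \eqref{ibp}, $\int_B|v|\MA(u)\lesssim\int_{B(0,r+3)}|v|$. Now use that $|v|$ is superharmonic.

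(ii) Let
$$h=-2\beta+\frac{\beta\sum_i\log(1+|\pi_i|^2/\delta^2)}{2N\log(1+\rho^2/\delta^2)}\in\mathcal P.$$
On $B(0,\rho)$ we have $-2\beta\le h\le-3\beta/2$. Replacing $u$ by $\max(u,h)$ in this ball changes $u$ only on a compact subset of $\{u<-\beta\}$. The new function is in $\mathcal P$ and equals $h$ on $\{u<-2\beta\}$. By \eqref{ibp}, $\int_{\{u<-\beta\}}\MA(u)\ge\int_{\{u<-2\beta\}}\MA(h)$. Finally, $\Delta\log(1+|\pi_i|^2/\delta^2)\ge\delta^{-2}$ for $|\pi_i|\le\delta$.
\end{proof}

\subsection{Weights}
Let $C_0$ be a large dimensional constant. Denote by $\mathcal W$ the set of functions $\omega\ge0$ on $\R^N$ with these two properties.
\begin{itemize}
\item[(W1)] $\omega(w)\le C_0\,\omega(w')$ if $|w-w'|\le1$.
\item[(W2)] If $\mathcal A$ is an invertible affine map with $\operatorname{diam}\mathcal A([0,1]^N)\le R^3$, and $E_1,\dots,E_N\subset[0,1]$ have measure at least $\lambda>0$, then
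$$\avg_{E_1\times\dots\times E_N}\omega\circ\mathcal A\le(\log R)^{C_0}\lambda^{-1}\inf_{[0,1]^N}\omega\circ\mathcal A.$$
\end{itemize}
The set $\mathcal W$ is closed under convergent sums with positive coefficients. The point of (W2) is that the loss is $\lambda^{-1}$ rather than $\lambda^{-N}$. Put $g^*(w)=\sup_{|w'-w|\le N}g(w')$.

\begin{proposition}\label{major}
Every $g\ge0$ with $g^*\in L^N$ has a majorant $\omega\in\mathcal W$ with $\|\omega\|_N\le(\log R)^C\|g^*\|_N$.
\end{proposition}

\begin{proof}
\step{Step 1: an obstacle problem.} Let $X\subset\R^N$ be a nonempty union of unit lattice cubes, of diameter $O(R^3)$. We may assume $0\in X$. Put $h(\zeta)=\min(0,\operatorname{dist}(\zeta,X)-2)$ on $\R^{3N}$, and let $u$ be the supremum of all continuous psh functions on $\mathbb H^N$ that lie below $h$. Translating competitors shows that $u$ is $1$-Lipschitz and independent of the omitted variables, so $u\in\mathcal P$. One competitor gives
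\begin{equation}\label{barrier}
u\ge\max\big(-2,-CR^3/|\zeta_1|,\dots,-CR^3/|\zeta_N|\big).
\end{equation}
The maximum principle gives $u<0$. On a small ball in $\{u<h\}$, the replacement in (A3) is again a competitor, so it equals $u$. Hence $\MA(u)$ is carried by $\{u=h\}\subset\{h<0\}$, and Lemma~\ref{lem:MA}(i) yields $\int\MA(u)\lesssim|X|$.

Let $\Omega(\zeta)$ be the average of $-u$ over $B(\zeta,1)\subset\R^{3N}$. Then $-\Omega\in\mathcal P$ and $\Omega\ge1$ on $X$. Since $-u$ is positive and superharmonic, $\Omega\le-u$ and $\Omega$ varies by a bounded factor over bounded distances. By Lemma~\ref{lem:MA}(ii) and \eqref{barrier},
$$|\{w\in\R^N:\Omega(w)>\beta\}|\lesssim(\log R)^N\beta^{-N}|X|,\qquad R^{-3}\le\beta\le2.$$
Consequently $\int_B\Omega^N\le(\log R)^C|X|$ for every cube $B\subset\R^N$ of side $O(R^3)$.

\step{Step 2: $\Omega$ satisfies \textup{(W2)}.} Extend $\mathcal A$ to $(\R^3)^N$ and let $v=-\Omega\circ\mathcal A\in\mathcal P$. This function varies by a bounded factor over distances $O(\delta)$, where $\delta\sim R^{-3}$ is dyadic. So we may average each density $\1_{E_i}/|E_i|$ over the dyadic intervals of length $\delta$. The averaged densities are at most $\min(\lambda^{-1},\delta^{-1})$, and we may assume that $\lambda/\delta$ is a positive integer. Each of them is then a convex combination of uniform densities on unions of exactly $\lambda/\delta$ intervals. We may therefore assume that each $E_i$ is such a union.

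Let $\varphi_i(\zeta_i)=-\sum_a\min(2,4\delta/|\zeta_i-a|)$, summed over the centers $a$ of the intervals of $E_i$. For $s>0$ put
$$u_s=\max(v/s,\varphi_1,\dots,\varphi_N),\qquad Y=\{w\in\textstyle\prod_iE_i:|v(w)|>Cs\}.$$
Then $u_s\le-2$ when $w\in Y$ and $\max|\pi_i|\le\delta$. On $U=\{u_s<-\lambda/2\}$ we have $\max|\zeta_i|\le9$ and $|v|>s\lambda/2$. Lemma~\ref{lem:MA}(ii), \eqref{ibp} and Lemma~\ref{lem:MA}(i) give, in turn,
$$\frac{|Y|}{(\log R)^N}\lesssim\int_U\MA(u_s)=\int_U\MA(\max(u_s,-\lambda))
\lesssim\frac{\lambda^N}{s\lambda}\inf_{[0,1]^N}|v|.$$
This is the weak form of (W2). Since $v$ is essentially constant on each of $\delta^{-N}$ cubes, the strong form costs one more logarithm.

\step{Step 3: general $g$.} Tile $\R^N$ by lattice cubes $B$ of side $\sim R^3$, with centers $c_B$. Decompose $g\1_B$ into $O(\log R)$ dyadic levels, thickened to unit cubes, using $X=B$ for the values below $R^{-3}\sup_Bg$. Steps 1 and 2 give $\omega_B\ge g\1_B$ satisfying (W1) and (W2), with $\|\omega_B\|_{L^N(B')}\le(\log R)^C\|g^*\|_{L^N(B)}$ for every tile $B'$. Take $\omega=C\sum_B\langle(w-c_B)/R^3\rangle^{-N-1}\omega_B$. The cutoffs vary by a bounded factor on sets of diameter $R^3$, and Young's inequality gives the norm bound.
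\end{proof}

We also need, for certain parallelepipeds $\Pi\subset\R^d$, the property
\begin{itemize}
\item[(W3)] $\avg_\Pi\omega(\cdot,t)^N\lessapprox\inf_\Pi\omega(\cdot,t)^N$ for all $t$.
\end{itemize}

\begin{corollary}\label{frames}
Every $g\ge0$ with $g^*\in L^N$ has a majorant $\omega\in\mathcal W$, with $\|\omega\|_N\lessapprox\|g^*\|_N$, such that the following holds for each fixed $J$. Given $2\le B\le R$ and $J$ real $d\times d$ matrices $G$ with $\|G\|,\|G^{-1}\|\le B$, there is $\omega'\in\mathcal W$ with $\omega\le\omega'\le B^{CJ}\omega$ which satisfies \textup{(W3)} on all translates of the sets $G(\prod_i[0,s_i])$, $1\le s_i\le R$, $s_i/s_{i'}\le B$.
\end{corollary}

\begin{proof}
We use Rubio de Francia's iteration twice. For a finite list $\mathcal G$ of invertible integer matrices, let $\mathcal M_{\mathcal G}h(z,t)$ be the supremum of $(\avg_{z+G\Pi}h(\cdot,t)^N)^{1/N}$ over $G\in\mathcal G$ and $\Pi=\prod[-s_i,s_i]$, with dyadic $s_i\in[R^{-3},R^3]$. This operator is sublinear, preserves (W1), and has norm $\lessapprox1$ on $L^N$.

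Given $h_0=h\in\mathcal W$, choose majorants $h_{j+1}\in\mathcal W$ of $\mathcal M_{\mathcal G}h_j$ with $\|h_{j+1}\|_N\le\Lambda\|h_j\|_N$, where $\Lambda\lessapprox1$ depends only on $R$ and $\#\mathcal G$. Then $h^{\mathcal G}=\sum_j(2\Lambda)^{-j}h_j\in\mathcal W$ satisfies
$$h\le h^{\mathcal G},\qquad\|h^{\mathcal G}\|_N\le2\|h\|_N,\qquad\mathcal M_{\mathcal G}h^{\mathcal G}\le2\Lambda h^{\mathcal G}.$$
Put $c(\mathcal G)=\prod_{G\in\mathcal G}c\|G\|^{-d^2-1}$, with $c$ so small that the sum over all nonempty lists is at most $1$. Let $g_0$ be the majorant of $g$ from Proposition~\ref{major}, and set
$$g_{j+1}=\sum_{\mathcal G}c(\mathcal G)g_j^{\mathcal G},\qquad\omega=\sum_j4^{-j}g_j,\qquad\omega'=\sum_j4^{-j}g_j^{\mathcal G}.$$
Then $\|\omega\|_N\le2\|g_0\|_N$, $\omega\le\omega'\le4c(\mathcal G)^{-1}\omega$ and $\mathcal M_{\mathcal G}\omega'\le2\Lambda\omega'$. Take for $\mathcal G$ the matrices $CB^2G$, with entries rounded to integers. Rounding distorts a box with side ratios at most $B$ by a bounded factor, so (W3) follows.
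\end{proof}

The next estimate is a form of the Nikodym maximal inequality, which is also a consequence of \cite{OAI}. Its reduction to the Kakeya maximal inequality is from \cite{Ta}.

\begin{corollary}\label{nik}
For $g\ge0$ on $\R^{n+1}$, let
$$\mathcal Ng(y)=\sup_{|\eta|\le R}\iint\langle t\rangle^{-n-2}\langle y'-y-t\eta\rangle^{-n-2}g(y',t)\,dy'dt.$$
Then $\|\mathcal Ng\|_{L^{n+1}(\R^n)}\lessapprox\|g\|_{n+1}$.
\end{corollary}

\begin{proof}
For $\rho\ge1$ and $|\xi|\le1$, let $\mathcal Kg(\xi)$ be the largest average of $g$ over a tube $\{|y-y_0-t\xi|_\infty\le1,\ 0\le t\le\rho\}$ with $|y_0|\le\rho$. Apply Proposition~\ref{major} in $\R^{n+1}$, with $C\rho$ in place of $R$, to the averages of $g$ over unit balls. The $4\rho$-fold dilate of such a tube contains $(t\xi,t)$ for $\rho^2\le t\le2\rho^2$. Hence (W2) gives $\mathcal Kg(\xi)\lesssim\rho\log^C(2\rho)\,\omega(t\xi,t)$ for these $t$. Integrating in $\xi$ and $t$,
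$$\|\mathcal Kg\|_{n+1}\lesssim\rho^{-1}\log^C(2\rho)\|g\|_{n+1}.$$

After convolving $g$ in $y'$, we may replace the second factor in $\mathcal N$ by the indicator of $|y'-y-t\eta|\le1$. The range $|t|\le1/R$ is trivial. Consider $s\le t\le2s$, $s\ge1/R$; negative $t$ are treated alike. This part is local at scale $\rho=sR$, so assume $|y|\le\rho$. The map $(y',t)\mapsto(sy'/t,\rho s/t)$ has Jacobian $\sim\rho/s$ and sends our tube into one of those above, with $\xi=y/\rho$ and $y_0=s\eta$. So this part has norm $\lesssim\langle s\rangle^{-n-2}s^{n/(n+1)}\log^C(2sR)$. Sum over dyadic $s$.
\end{proof}

\section{Proof of Theorem~\ref{th1}}\label{sec3}

Here we assume Theorem~\ref{th2}, with $d=m+n$. We rescale to frequency one and work on $\mathbb X_R=(\R/2\pi R\Z)^m\times\R^n$, with $z=(x,y)$ and $t\in I_R=[-2R^2,2R^2]$. Let $U(t)=e^{it\Delta/2}\chi(D)$, where $\chi$ is any fixed tensor product of smooth even functions which is supported in the open unit ball. Call $f\in L^2(\mathbb X_R)$ \emph{normalized} if $\|f\|_{L^\infty_yL^2_x}\lesssim R^{-n}$. The $y$-kernel of $U(t)$ has $L^1$ norm $O(\langle t\rangle^{n/2})$. So for normalized $f$ and $t\in I_R$, the function $u=Uf$ satisfies
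\begin{equation}\label{sup}
\|u(t)\|_{L^\infty_yL^2_x}+\|u(t)\|_\infty+\|\nabla_{z,t}u(t)\|_\infty\lesssim1.
\end{equation}

\begin{proposition}\label{crit}
If $f$ is normalized, then $\int_{\mathbb X_R\times I_R}|Uf|^{p_c}\lessapprox\|f\|_2^2$.
\end{proposition}

\begin{proof}
Using Fourier series in $x$ and a smooth translation-invariant partition of the $y$-frequencies at scale $1/R$, write $\chi(D)f=\sum_ve^{ik\cdot x}f_v(y)$, where $v=(k,\eta)\in R^{-1}\Z^d$. By Bessel's inequality, $h=\sum_v|f_v|^2$ satisfies
$$\int h\lesssim R^{-m}\|f\|_2^2,\qquad\|h\|_\infty\lesssim R^{-m-2n}.$$
Lift $Uf$ to $\R^{d+1}$ and let $F=\Psi(x/R^2,t/R^2)Uf$, where $\Psi$ is a Schwartz function with compact Fourier support and $|\Psi|\ge1$ on $[-2,2]^{m+1}$. The pieces $F_v$ form a family at scale $R$. The usual kernel bound for frequencies within $O(1/R)$ of $\eta$ gives
$$|F_v|^2*\phi_{v,R}\lesssim\langle x/R^2\rangle^{-N}\langle t/R^2\rangle^{-N}
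\int|f_v(y')|^2\Big\langle\frac{y-y'-t\eta}R\Big\rangle^{-N}\frac{dy'}{R^n}.$$
Hence $\int(\mathcal SF)^2\lesssim R^{2m+2}\int h$. The dual of Corollary~\ref{nik}, rescaled, gives
$$\int(\mathcal SF)^{2+2/n}\lessapprox R^{2m+2}\int h^{1+1/n}\lesssim R^{2m+2-(m+2n)/n}\int h.$$
By Theorem~\ref{th2}, $\int|F|^{p_c}\lessapprox R^{2m}\int h\lesssim R^m\|f\|_2^2$. It remains to note that the region $|x|\le R^2$ contains $\sim R^m$ periods.
\end{proof}

Next we remove the loss $R^\varepsilon$.

\begin{lemma}\label{eps}
Let $p>p_c$. If $f$ is normalized and $\|f\|_2\lesssim1$, then for all $\mu>0$ the set $X=\{w\in\mathbb X_R\times I_R:|Uf|>\mu\}$ satisfies $\mu^p|X|\lesssim\|f\|_2^2$.
\end{lemma}

\begin{proof}
By \eqref{sup} we may assume $\mu\le1/2$. Let $u=Uf$, and define $X'$ like $X$ with $\mu/2$ in place of $\mu$. Dispersion in $y$, together with the rapid decay of the kernel at distances beyond $2|t-t'|$, shows that $U(t)U(t')^*$ has kernel
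\begin{equation}\label{disp}
O\big(\langle\operatorname{dist}(w,w')\rangle^{-1/2}\big).
\end{equation}
The $TT^*$ argument gives $\mu|X'|\lesssim|X'|^{1-1/(4N)}$, that is, $|X'|\lesssim\mu^{-4N}$. By \eqref{sup}, $|X'\cap B(w,1)|\gtrsim\mu^N$ for $w\in X$.

Fix a large integer $M$, and put $r_0=C/\mu$, $r_{i+1}=r_i^{20N}$. It suffices to prove
\begin{equation}\label{goal}
\mu^{p_c}|X|\le C_{M,\varepsilon}\,\mu^{-5N/M}r_M^\varepsilon\|f\|_2^2,
\end{equation}
for we can then take $M$ large and $\varepsilon$ small. If $r_M^2\ge R$, this is Proposition~\ref{crit}. Assume $r_M^2<R$. For each $w\in X$ there is $i<M$ with
$$|X'\cap B(w,r_{i+1})|\lesssim\mu^{-5N/M}|X'\cap B(w,r_i)|.$$
Fix $i$ and put $r=r_i$. Let $X_i$ be the set of these $w$, and let $\{w_l=(z_l,t_l)\}$ be a maximal $r_{i+1}$-separated subset. It has $O(\mu^{-5N})$ points, and
\begin{equation}\label{cover}
|X_i|\lesssim\mu^{-5N/M}\sum_l|X'\cap B(w_l,r)|.
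\end{equation}

Let $f_l=\psi((z-z_l)/r^2)u(z,t_l)$, where $\psi$ is a smooth tensor product cutoff supported in $[-1,1]^d$ and equal to $1$ on $[-1/2,1/2]^d$. By \eqref{disp} and Schur's test, $\sum_l\|f_l\|_2^2\lesssim\|f\|_2^2$. Regard $f_l$ as a function on $\mathbb X_{r^2}$ and put $g_l=e^{-ir^4\Delta/2}f_l$.

We claim that $g_l$ is normalized on $\mathbb X_{r^2}$. The operations in $x$ that lead from $f$ to $g_l$ are bounded on $L^2_x$ and commute with those in $y$. At a point $y$, the latter amount to pairing $f$ with a constant multiple of
$$r^{-2n}\chi(D_y)e^{it_l\Delta_y/2}\big[\psi((\cdot-y_l)/r^2)e^{-i|y-\cdot|^2/(2r^4)}\big],$$
where $\chi,\psi$ now denote the $y$-factors. The bracket is a modulated bump of width $r^2$. So this function has $L^1$ norm $\lesssim(1+R^2/r^4)^{n/2}\lesssim R^nr^{-2n}$, and the claim follows.

Let $\tilde U$ be the evolution on $\mathbb X_{r^2}$, with a cutoff equal to $1$ on $\operatorname{supp}\chi$. The lifts of $u(t_l)$ and $f_l$ to $\R^d$ are bounded and agree on $B(z_l,r^2/2)$. Hence $u=\tilde U(r^4+t-t_l)g_l+O(r^{-2})$ on $B(w_l,r)$, and the error is below $\mu/4$. Proposition~\ref{crit} at scale $r^2$ gives $\mu^{p_c}|X'\cap B(w_l,r)|\le C_\varepsilon r^\varepsilon\|f_l\|_2^2$. With \eqref{cover}, this proves \eqref{goal}.
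\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
Let $E\subset\T^m\times B$, where $B$ is a cube of side $R$. Lemma~\ref{eps} applies to $R^{-n-m/2}\1_E(z/R)$. Thus $e^{it\Delta}\chi(D/R)$, acting on data supported in $\T^m\times B$, has restricted weak type $(p,p)$ with constant $CR^{\alpha(p)}$, for every $p>p_c$. Interpolation gives the strong type. The kernel decays rapidly for $|y|\ge CR$, so we can sum over cubes $B$:
\begin{equation}\label{dyadic}
\|e^{it\Delta}\chi(D/R)f\|_{L^p(\TmRn\times[0,1])}\lesssim R^{\alpha(p)}\|f\|_p,\qquad p_c<p\le\infty.
\end{equation}

Fix $p\in(p_c,\infty)$. Let $f=\sum_{j\ge0}f_j$ be a Littlewood--Paley decomposition, $u_j=e^{it\Delta}f_j$ and $c_j=2^{j\alpha(p)}\|f_j\|_p$. Let $\varphi_j(z)=2^{jd}\langle2^jz\rangle^{-2N}$ and $\mathcal A_jg=(|g|^{p/2}*\varphi_j)^{2/p}$. For $j\le k$, \eqref{sup} gives
$$|u_k|^2*\varphi_j\lesssim2^{jm+2kn}\|f_k\|_\infty^2=2^{-m(k-j)}2^{2k\alpha(\infty)}\|f_k\|_\infty^2.$$
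So composition with the sublinear operator $\mathcal A_j$ improves the $L^\infty$ bound in \eqref{dyadic}, for $R\sim2^k$, by a power of $2^{j-k}$. It preserves the bound at an exponent between $\max(p_c,p/2)$ and $p$. Interpolating, and using $|u_j|\lesssim\mathcal A_ju_j$, we get for some $\delta>0$
$$\int|u_ju_k|^{p/2}\lesssim\int|u_j\,\mathcal A_ju_k|^{p/2}\lesssim2^{-\delta(k-j)}(c_jc_k)^{p/2}.$$
Take an integer $M\ge p$. The Littlewood--Paley inequality on $\TmRn$ (see \cite[Section 2]{CGSY}) and H\"older's inequality give
\begin{align*}
\|e^{it\Delta}f\|_p^p\lesssim\int\Big(\sum_j|u_j|^{p/M}\Big)^M
&\lesssim\sum_{j_1\le\dots\le j_M}2^{-2\delta(j_M-j_1)/M}\prod_ic_{j_i}^{p/M}\\
&\lesssim\sum_jc_j^p\lesssim\|f\|_{W^{\alpha(p),p}}^p.
\end{align*}
For $2<p\le p_c$, interpolate between $L^2$ and exponents slightly above $p_c$.
\end{proof}

\section{Proof of Theorem~\ref{th2}}\label{sec4}

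In this section
$$q=\frac N{n+1}\in[1,N],\qquad\theta=\frac2{q+1},\qquad\text{so that}\quad q\theta-1=1-\theta.$$

\subsection{A weighted Loomis--Whitney inequality}
For an arbitrary $W\ge0$, the next estimate holds with $L^N$ in place of $L^q$, by the Loomis--Whitney inequality.

\begin{proposition}\label{LW}
Let $K\le R$ be a power of $2$ and $Q=[0,K)^N$. Suppose $\omega>0$ satisfies \textup{(W2)} on axis-parallel boxes with sides at most $K$, satisfies \textup{(W3)} on axis-parallel boxes with sides in $[1,K]$, and $\omega(z,t)\lesssim\omega(z,t')$ for $|t-t'|\le R^{-3}$. Let $e_0=(0,1)$ and $e_i=(\mathbf e_i,\epsilon_i)$, where $\mathbf e_1,\dots,\mathbf e_d$ is the standard basis and $\epsilon_i\in\{0,1\}$.

Let $S\subset\Z^N\cap Q$ be nonempty, and suppose that every line in one of these directions which meets $S$ contains at least $K/L$ points of $S$. Then for every probability measure $\sigma$, the function $W=\omega^q*\sigma$ satisfies
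$$\inf_{S+[0,1)^N}W\lessapprox L^q\avg_QW.$$
\end{proposition}

We shall propagate a lower bound for $\omega$ along an increasing sequence of boxes. Their sides are chosen so that, at each step, the relevant set is almost a product and (W2) applies.

\begin{proof}
Fix a large integer $H$, and let $b\sim R^{1/H^4}$ be a power of $2$. It suffices to prove the estimate with a loss $b^{O(H^3)}$, the implied constant being dimensional. Logarithms, entropies $\sH$ and mutual informations $\sI$ are taken to base $b$, and $o(1)$ refers to $R\to\infty$. An interval of \emph{level} $r$ is a dyadic interval of length $\min(b^r,K)$. We use the levels $0\le r\le2H^4$ in space and $-4H^4\le r\le2H^4$ in time.

If a random box $\mathsf X$ has $M$ possible positions in a larger box determined by $\mathsf Y$, we call $\sD(\mathsf X|\mathsf Y)=\log M-\sH(\mathsf X|\mathsf Y)\ge0$ its \emph{deficiency}. Further conditioning on other coordinates increases the deficiency by the corresponding mutual information.

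Call a finite set \emph{uniform} for a partition if its nonempty parts have equal sizes up to a factor $b^{o(1)}$. Given boundedly many partitions, a set of at most $R^C$ elements has a subset of relative size $b^{-o(1)}$ which is uniform for all of them. Indeed, pigeonhole the dyadic sizes of the parts containing an element. Then repeatedly delete any part that retains less than a suitable negative power of $\log R$ times its original size. These deletions remove at most half of the pigeonholed set.

\step{Step 1: spatial levels.} For each $i\ge1$ and $r$, partition $S$ according to the $e_i$-line and the level $r$ interval containing $z_i$. Partition it also into $e_0$-lines. Replace $S$ by a uniform subset. The number of lines does not increase, so each still has at least $Kb^{-\Gamma}$ points, where $\Gamma=1+\log L$. We may assume $L\le K$, so $\Gamma=O(H^4)$. Let $\nu$ be the uniform probability measure on $S+[0,1)^N$, and let $\nu_0$ be the product of its $z$-marginal and $dt/K$. Then $\nu\le b^\Gamma\nu_0$.

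Let $g_i(r)$ be the deficiency under $\nu$ of the unit interval containing $z_i$, given the level $r$ interval and the $e_i$-line of the cell. It increases from $0$ to at most $\Gamma$, in steps of at most $1$. Put $r_i(j)=0$ for $j\le0$, and for $j\ge1$ let $r_i(j)$ be the largest level with $g_i\le jH$. Write $Z_i[j]$ for the level $r_i(j)$ interval containing $z_i$, and $Z[j]=(Z_i[j])_{i\le d}$. Thus $Z_i[j]=[0,K)$ once $jH\ge\Gamma$.

We have $g_i(r_i(j+1))-g_i(r_i(j))\le H+1$. By uniformity, given the line and $Z_i[j+1]$, the law of $Z_i[j]$ is at most $b^{H+2}$ times the uniform law. The other spatial coordinates are constant on the line, so averaging over lines gives:
\begin{equation}\label{cond}
\parbox{0.82\textwidth}{under $\nu_0$, given $Z_i[j+1]$ and intervals of any levels containing the other coordinates, the law of $Z_i[j]$ is at most $b^{H+2}$ times the uniform law.}
\end{equation}

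\step{Step 2: a level set.} It suffices to bound $\int\omega^qd\nu$ by $b^{q\Gamma+O(H^3)}\avg_Q\omega^q$, since we can apply this to translates of $\omega$ and integrate against $\sigma$. An \emph{atom} is a box of the lowest level in each coordinate. On an atom, $\avg\omega^q\lessapprox\inf\omega^q$. So there are $\beta>0$ and a union $Y$ of atoms in $S+[0,1)^N$, uniform for the partitions into boxes of all combinations of levels, such that
$$\omega\ge\beta\ \text{ on }Y,\qquad\int\omega^qd\nu\lessapprox\beta^qb^{-D},\qquad\text{where }b^{-D}=\nu(Y).$$
From now on $(z,t)$ is uniformly distributed on $Y$. Its relative entropy with respect to $\nu_0$ is at most $\Gamma+D$. Let $T[a]$ be the level $a$ interval containing $t$, and $\tau(j,a)=\sD(T[a]\,|\,Z[j])$, relative to $[0,K)$. This is nonincreasing in both variables, changes by at most $1$ when $a$ changes by $1$, vanishes at the top level, and is at most $\Gamma+D$.

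\step{Step 3: time levels.} Let $J=\lceil\Gamma/H\rceil+H=O(H^3)$. For $c\in[H^3,2H^3]$ and $0\le j\le J$ put $c_j=\Gamma+D+c-jH\ge0$. Let $a_0$ be the lowest level, and let $a_{j+1}$ be the least $a\ge a_j$ with $\tau(j+1,a)\le c_{j+1}$. Write $T^j=T[a_j]$. If $a_{j+1}>a_j$, then $\tau(j+1,a_{j+1})>c_{j+1}-1$, while $\tau(j+1,a_j)\le c_j$. Hence
\begin{equation}\label{time}
\sD(T^j|Z[j+1],T^{j+1})\le H+1,\qquad\tau_*:=\tau(J,a_J)\le D+2H^3.
\end{equation}
We claim that $c$ can be chosen so that
\begin{equation}\label{iota}
\sum_{j<J}\iota_j=O(H^3),\qquad\iota_j:=\sI(Z[j-H];T^j\,|\,Z[j+1],T^{j+1}).
\end{equation}
The numbers $I_{l,a}=\sI(Z[l];T[a]\,|\,Z[l+1],T[a+1])$, $l\ge0$, have sum $\sI(Z[0];T[a_0])=O(H^4)$. By the chain rule, $\iota_j$ is their sum over $j-H\le l\le j$ and $a_j\le a<a_{j+1}$. A pair $(l,a)$ occurs for at most one $j$, and then
$$c_l\ge\tau(l,a)\ge\tau(j+1,a)>c_{j+1}\ge c_l-H(H+1).$$
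For uniformly random $c$ this has probability $O(1/H)$. The claim follows, and we fix $c$.

\step{Step 4: spatial offsets.} For $h\in\{0,\dots,H-1\}^d$ let $Z_i^j=Z_i[j-h_i]$, $Z^j=(Z_i^j)_i$ and $B^j=Z^j\times T^j$. We claim that $h$ can be chosen so that
\begin{equation}\label{kappa}
\sum_{j<J}\kappa_j=O(H^3),\qquad\kappa_j:=\sum_i\sH(Z_i^j|B^{j+1})-\sH(Z^j|B^{j+1}).
\end{equation}
Indeed, $\kappa_j\le\sum_i\sI(Z_i^j;Z^j_{\ne i}|B^{j+1})$. Sum the $i$-th term over $h_i$, with the other offsets fixed. By the chain rule the result is at most $\sH(Z^j_{\ne i}|Z^{j+1}_{\ne i})$, and the sum of these over $j$ is $O(H^4)$. Averaging over $h$ proves the claim.

\step{Step 5: propagation.} Put $\delta_{0j}=\sD(T^j|B^{j+1})$, $\delta_{ij}=\sD(Z_i^j|B^{j+1})$ and
$$C_j=\sD(B^j|B^{j+1})-\sum_{i=0}^d\delta_{ij}.$$
Since $Z[j-H]\subset Z^j\subset Z^{j+1}\subset Z[j+1]$, the chain rule and \eqref{time} give
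\begin{equation}\label{small}
0\le C_j\le\iota_j+\kappa_j,\qquad\delta_{0j}\le H+1+\iota_j.
\end{equation}
Let $\beta b^{-\ell_j}$ be the infimum of $\omega$ over all possible boxes $B^j$, so $\ell_0\le0$. We claim that
\begin{equation}\label{onestep}
N(\ell_{j+1}-\ell_j)\le\delta_{0j}+\sum_{i=1}^d\max(\delta_{ij},\delta_{0j})+NC_j+o(1).
\end{equation}
Fix a value $\Pi_1\times\dots\times\Pi_d\times\Pi_0$ of $B^{j+1}$. Let $U$ be the union of the possible boxes $B^j$ in it, and let $E_i\subset\Pi_i$ be the projections of $U$. By uniformity, $E_i$ has density $b^{-\delta_{ij}+o(1)}$ in $\Pi_i$, and $U$ has density $b^{-C_j+o(1)}$ in $\prod E_i$. Let $\lambda=|E_0|/|\Pi_0|$.

For $i\ge1$, cover $E_i$ by the maximal dyadic subintervals of $\Pi_i$ in which it has density at least $\lambda$. These densities agree up to a factor $2$, and the intervals fill a proportion $b^{-(\delta_{ij}-\delta_{0j})_++o(1)}$ of $\Pi_i$. Let $P$ be a product of $d$ such intervals, and let $\vartheta_P$ be the density of $U$ in $(P\times\Pi_0)\cap\prod E_i$. By (W2),
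$$\omega\gtrapprox\lambda\,\vartheta_P\,\beta b^{-\ell_j}\quad\text{on }P\times\Pi_0.$$
The mean of $\vartheta_P$, weighted by $|P|$, is $b^{-C_j+o(1)}$. By Jensen's inequality, for every $t\in\Pi_0$,
$$\avg_{\Pi_1\times\dots\times\Pi_d}\omega(\cdot,t)^N\gtrapprox
b^{-\sum_{i\ge1}(\delta_{ij}-\delta_{0j})_+}\big(\beta b^{-\ell_j-\delta_{0j}-C_j}\big)^N.$$
Now (W3) gives \eqref{onestep}.

\step{Step 6: summation.} Reveal first $T^J$, and then $Z_1^j,\dots,Z_d^j,T^j$ for $j=J-1,\dots,0$. The chain rule splits the relative entropy with respect to $\nu_0$ into nonnegative terms. The term of $T^J$ is $\tau_*$, and that of $T^j$ is at least $\delta_{0j}$. By \eqref{cond}, that of $Z_i^j$ is at least $(\delta_{ij}-H-2)_+$. Thus
$$\tau_*+\sum_j\delta_{0j}+\sum_j\sum_{i\ge1}(\delta_{ij}-H-2)_+\le\Gamma+D.$$
Sum \eqref{onestep}, and use \eqref{iota}--\eqref{small} and $J(H+2)=\Gamma+O(H^3)$. We obtain
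$$N\ell_J\le d\Gamma+(\Gamma+D-\tau_*)+O(H^3).$$
Since $Z^J=[0,K)^d$, the possible boxes $B^J$ fill a proportion at least $b^{-\tau_*}$ of $Q$. Therefore $\avg_Q\omega^q\ge\beta^qb^{-q\ell_J-\tau_*}$. Finally, by \eqref{time},
$$q\ell_J+\tau_*\le q\Gamma+\frac qND+\Big(1-\frac qN\Big)\tau_*+O(H^3)\le q\Gamma+D+O(H^3).$$
This is the bound required in Step 2.
\end{proof}

\subsection{Weighted decoupling}
Fix a nonzero weight $\omega$ as in Corollary~\ref{frames}. For $0\le k\le d$ and $1\le K\le R$, let $\mathcal V_k(K)$ be the set of functions on $\R^{k+1}$ of the form
\begin{equation}\label{class}
V(z',t)=\big((\omega^q\circ\mathcal A)*\sigma\big)(z',0,t),\qquad\mathcal A(z,t)=(\rho Oz+\rho^2tu,\rho^2t).
\end{equation}
Here $O$ is orthogonal, $1\le\rho\le R/K$ and $|u|+2/\rho\le2+d-k$. Also $\sigma$ is a probability measure which changes by a factor at most $2^{10N}$ under translation by at most $K$ along any of the last $d-k$ spatial axes.

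Families and the kernels $\phi_{v,r}$ are defined on $\R^{k+1}$ as before, with the same exponent $10N$. Let $\gamma_r$ on $\R^{k+1}$ and $\psi_r$ on $\R$ be the probability densities proportional to $\langle w/r\rangle^{-20N}$ and $\langle s/r\rangle^{-10N}$. If $1\le r\le r'$ and $|v-v'|\lesssim1/r$, then
\begin{equation}\label{kernels}
\phi_{v,r}*\phi_{v',r'}\lesssim\phi_{v',r'},\qquad\gamma_r*\phi_{v',r'}\lesssim\phi_{v',r'},\qquad\gamma_r*\gamma_{r'}\lesssim\gamma_{r'}.
\end{equation}
The following closure properties are immediate from \eqref{class}. Let $V\in\mathcal V_k(K)$, $|v|\le1$ and $2\le r\le K$.
\begin{itemize}
\item[(V1)] The convolution of $V$ with a probability measure is in $\mathcal V_k(K)$.
\item[(V2)] $V(rz+r^2tv,r^2t)$ is in $\mathcal V_k(K/r)$.
\item[(V3)] If $O'$ is orthogonal, convolving $V(O'z+tv,t)$ with $\psi_r$ in $z_k$ and then fixing $z_k$ gives an element of $\mathcal V_{k-1}(r)$.
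\end{itemize}

\begin{proposition}\label{dec}
For $V\in\mathcal V_k(K)$ and every family at scale $K$ on $\R^{k+1}$,
$$\int|F|^2V^\theta\lessapprox\sum_v\int|F_v|^2(V*\phi_{v,K})^\theta.$$
\end{proposition}

\begin{proof}
Let $\mathfrak D(K)$ be the best constant, for fixed $k$, $A$ and $R$. We have $|F_v|^2\lesssim|F_v|^2*\phi_{v,K}$. So the Cauchy--Schwarz and Jensen inequalities give $\mathfrak D(K)\lesssim K^k$. This settles $k=0$. Let $k\ge1$, and assume the result for $k-1$ and all $A$.

For dyadic $r$, an \emph{$r$-cap} $\vartheta$ is a nonempty set consisting of all indices $v$ in a dyadic cube of side $2^{-k}/r$. Choose $v_\vartheta\in\vartheta$, and put $F_\vartheta=\sum_{v\in\vartheta}F_v$ and $\phi_\vartheta=\phi_{v_\vartheta,r}$. Define
$$\Sigma(r)=\sum_{r\text{-caps }\vartheta}\int|F_\vartheta|^2(V*\phi_\vartheta)^\theta.$$
Fix a large integer $P$. Let $K_0\sim R^\kappa$ be dyadic, where $\kappa>0$ is small in terms of $P$, and put $K_1=K_0^P$ and $r_l=K_1^l$. Only $l\le2^PP^{N+1}$ will occur, so we can arrange that all the scales below are at most $R^{1/P}$. We shall prove, for $K\ge R^{1/P}$, that
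\begin{equation}\label{rec}
\int|F|^2V^\theta\lessapprox\max_{K_0\le r\le R^{1/P}}r^{C/P}\Sigma(r).
\end{equation}
By parabolic rescaling, (V1), (V2) and \eqref{kernels}, this gives $\mathfrak D(K)\lessapprox\max_rr^{C/P}\mathfrak D(K/r)$. After $O(1/\kappa)$ iterations we get $\mathfrak D(K)\lessapprox R^{C/P}$, and the proposition follows.

\step{Step 1: counting cubes along segments.} Call a $P$-tuple of points $v_\vartheta$ of $K_1$-caps \emph{transverse} if each entry has distance at least $1/K_0$ from the affine span of any $k$ or fewer earlier entries. Fix such a tuple. For each subtuple $v_0,\dots,v_k$, the matrix $G=(v_1-v_0,\dots,v_k-v_0)$ satisfies $\|G\|\lesssim1$ and $|\det G|\ge K_0^{-k}$. Let $K_2=CK_0^kK_1$ be dyadic. Apply Corollary~\ref{frames} to all the matrices $O(G\oplus I)$, with $B=K_2$. Replacing $\omega$ by $\omega'$ in \eqref{class} gives a function $V'$ with
\begin{equation}\label{Vprime}
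V\le V'\le K_1^{CP^N}V.
\end{equation}
Put $V_l=V'*\gamma_{r_l}$. For a dyadic cube $Q\subset\R^{k+1}$ of side $r_l$, $l\ge1$, choose a dyadic number $L(Q)$ with $V_l\sim L(Q)^qV_{l+1}$ on $Q$. Then $K_1^{-C}\le L(Q)\le K_1^C$.

We claim that at most $k$ entries of the tuple can be declared \emph{exceptional} for each $Q$, so that the following holds for every entry $v$ and every $L$:
\begin{equation}\label{xray}
\parbox{0.82\textwidth}{a segment of length $O(r_{l+1})$ with velocity within $1/K_1$ of $v$ meets $\lessapprox K_0^CK_1/L$ cubes $Q$ of side $r_l$ for which $L(Q)=L$ and $v$ is not exceptional.}
\end{equation}
It suffices to treat the cubes $Q$ with $L(Q)=L$ in one cube $Q^*$ of side $r_{l+1}$. Fix a subtuple and use the coordinates given by $(z,t)\mapsto r_l(Gz+tv_0,t)$. In these coordinates $v_0,\dots,v_k$ become the directions $e_0,\dots,e_k$, and $Q^*$ lies in a lattice cube of side $K_2$. The average of $V_l$ over that cube is at most $K_0^C\inf_{Q^*}V_{l+1}$.

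Let $S$ be any nonempty set of unit cells containing centers of our cubes $Q$. On these cells $V_l\gtrsim L^q\inf_{Q^*}V_{l+1}$. Rescale the remaining $d-k$ coordinates by $r_l$, and apply Proposition~\ref{LW} to the full cylinder over $S$, with $\epsilon_i=0$ for $i>k$. The hypotheses on the weight hold by the choice of $\omega'$. By the condition on $\sigma$, the convolved weight is essentially constant across the cylinder. We conclude that some line in a direction $e_i$, $i\le k$, meets $S$ in a nonempty set of $\lessapprox K_0^CK_1/L$ cells.

Start with all the cells. Remove those on such a line, assign $v_i$ to the corresponding cubes $Q$, and repeat until none is left. No line is used twice. The cubes met by a segment as in \eqref{xray}, with $v=v_i$, have their centers in cells on at most $K_0^C$ lines in direction $e_i$, and each cell contains $O(1)$ centers. So the bound in \eqref{xray} holds for the cubes to which $v_i$ was assigned.

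Do this for every subtuple, and call $v$ exceptional for $Q$ if it is never assigned to $Q$. Any $k+1$ entries include one that is assigned. This proves the claim.

\step{Step 2: good caps.} Let $Q_1$ be a dyadic cube of side $r_1$, with ancestors $Q_l$ of side $r_l$. For a transverse tuple put $L_l=L(Q_l)$ and $x(j)=j^{-1}\log_{K_1}\prod_{1\le l<j}L_l=O(1)$. Among the numbers $j=2^iP^{N+1}$, $0\le i<P$, there is one with $x(j)-x(2j)\le C/P$. Equivalently,
\begin{equation}\label{choice}
\prod_{l<j}L_l\le r_j^{C/P}\prod_{j\le l<2j}L_l.
\end{equation}
Fix such a $j$, and select an entry of the tuple which is exceptional for at most $2jk/P$ of the cubes $Q_l$, $l<2j$. Call a $K_1$-cap \emph{good} for $Q_1$ if it is selected from some transverse tuple.

No transverse tuple consists only of caps that are not good. Choosing entries greedily, we see that those caps lie within $O(1/K_0)$ of $O_P(1)$ hyperplanes $\Pi$. Assign each $K_0$-cap containing one of them to one nearby hyperplane, and let $F_\Pi$ be the sum of the $F_\vartheta$ over the $K_0$-caps assigned to $\Pi$. On $Q_1$,
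\begin{equation}\label{BG}
|F|^2\lesssim\sum_\Pi|F_\Pi|^2+K_1^k\sum_{\vartheta\text{ good for }Q_1}|F_\vartheta|^2.
\end{equation}

\step{Step 3: the narrow terms.} Multiply $F_\Pi$ by a Schwartz cutoff adapted to $Q_1$, with Fourier support in $B(0,1/K_1)$, and call the result $F'$. After a rotation and a Galilean transformation, $\Pi=\{v_k=0\}$. Since $|\xi_k|\lesssim1/K_0$ on the Fourier support of $F'$, Jensen's inequality gives
$$\int|F'|^2V^\theta\lesssim\int|F'|^2(V*_{z_k}\psi_{K_0})^\theta.$$
For fixed $z_k$, the pieces of $F'$ form a family at scale $K_0$ on $\R^k$, with a larger $A$. Apply (V3) and the induction hypothesis, and note that $\phi_{v',K_0}\otimes\psi_{K_0}\lesssim\phi_{v,K_0}$ for $v=(v',v_k)$. Integrating in $z_k$ and summing over $Q_1$, we find that the first sum in \eqref{BG} contributes $\lessapprox\Sigma(K_0)$.

\step{Step 4: the broad terms.} Sort the pairs consisting of a cube $Q_1$ and a good cap $\vartheta_1$ by the tuple, the selected entry, the number $j$, the values $L_l$ for $l<2j$, and the set of exceptional $l<2j$. There are $\lessapprox K_1^{CP}$ types. Fix one, and let $X_l$ be the union of the corresponding cubes $Q_l$. Put $\lambda_l=K_0^C/L_l$ if $l$ is not exceptional, and $\lambda_l=K_1^C/L_l\ge1$ otherwise. Then $\lambda_lL_l\ge1$, and
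\begin{equation}\label{loss}
\prod_{l<2j}\lambda_lL_l\le r_j^{C/P}.
\end{equation}
For $v\in\vartheta_1$ let $\mathsf m_l$ be the uniform probability measure on $\{(tv,t):|t|\le r_{l+1}\}$. By \eqref{xray}, $\1_{X_l}*\mathsf m_l\lessapprox\lambda_l$, and this function is supported within $O(r_{l+1})$ of $X_{l+1}$. Put
$$h_l=\1_{X_l}*\gamma_{r_l},\qquad\tilde h_l=(V_j^\theta\1_{X_l})*\gamma_{r_l}.$$
Since $V_j$ is essentially constant at scale $r_j$, we get
\begin{equation}\label{push}
h_l*\mathsf m_l\lessapprox\lambda_lh_{l+1}\quad(l<2j),\qquad
\tilde h_l*\mathsf m_l\lessapprox\lambda_l\tilde h_{l+1}\quad(l<j).
\end{equation}

The Fourier support of $F_{\vartheta_1}$ has diameter $O(1/r_1)$. By local constancy and Jensen's inequality on each $Q_1$,
\begin{equation}\label{start}
\int_{X_1}|F_{\vartheta_1}|^2V^\theta\lesssim\prod_{l<j}L_l^{q\theta}\int|F_{\vartheta_1}|^2\tilde h_1.
\end{equation}
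Let $\vartheta\subset\vartheta_1$ be an $r_l$-cap, $l<j$. Since $r_{l+1}\le r_l^2$, we have $|F_\vartheta|^2\lesssim|F_\vartheta|^2*\Phi$, where $\Phi$ is the probability density proportional to $(1+|z-tv_\vartheta|/r_l+|t|/r_{l+1})^{-30N}$. Taking $v=v_\vartheta$, we have $\Phi\lesssim\Phi*\mathsf m_l$ and $\Phi*\gamma_{r_{l+1}}\lesssim\gamma_{r_{l+1}}$. By \eqref{push} and local $L^2$ orthogonality at scale $r_{l+1}$,
\begin{equation}\label{iter}
\int|F_\vartheta|^2\tilde h_l\lessapprox\lambda_l\int|F_\vartheta|^2\tilde h_{l+1}
\lesssim\lambda_l\sum_{r_{l+1}\text{-caps }\vartheta'\subset\vartheta}\int|F_{\vartheta'}|^2\tilde h_{l+1}.
\end{equation}

For an $r_j$-cap $\vartheta\subset\vartheta_1$, local constancy lets us replace $\tilde h_j$ by $\tilde h_j*\phi_\vartheta$. Since $r_{2j}=r_j^2$, we have $\phi_\vartheta\lesssim\phi_\vartheta*\mathsf m_l$ for all $l<2j$. So \eqref{push} and $h_{2j}\le1$ give $h_j*\phi_\vartheta\lessapprox\prod_{j\le l<2j}\lambda_l$. By H\"older's inequality and \eqref{kernels},
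\begin{equation}\label{end}
\tilde h_j*\phi_\vartheta\lesssim(V'*\phi_\vartheta)^\theta(h_j*\phi_\vartheta)^{1-\theta}
\lessapprox(V'*\phi_\vartheta)^\theta\prod_{j\le l<2j}\lambda_l^{1-\theta}.
\end{equation}
By \eqref{loss}, the product of the factors in \eqref{start}, \eqref{iter} and \eqref{end} is at most
$$r_j^{C/P}\Big(\prod_{l<j}L_l\Big)^{q\theta-1}\Big(\prod_{j\le l<2j}L_l\Big)^{-(1-\theta)}.$$
This is at most $r_j^{C/P}$, by \eqref{choice} and $q\theta-1=1-\theta\ge0$. The number of types and the losses in \eqref{Vprime} and \eqref{BG} are also $\lessapprox r_j^{C/P}$, because $j\ge P^{N+1}$. So the second sum in \eqref{BG} contributes $\lessapprox\max_jr_j^{C/P}\Sigma(r_j)$. This proves \eqref{rec}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
Let $p=2+4/(d+n)$, so that $pq\theta/N=p-2$. Apply Corollary~\ref{frames} to $g=|F|^{p/N}$. Since $\widehat F$ is supported in a ball of radius $O(1)$, we have $\|g^*\|_N^N\lesssim\|F\|_p^p<\infty$. Thus $V=\omega^q\in\mathcal V_d(R)$ satisfies $|F|^{p-2}\le V^\theta$ and $\|V\|_{n+1}^\theta\lessapprox\|F\|_p^{p-2}$. By Proposition~\ref{dec} and H\"older's inequality,
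\begin{align*}
\|F\|_p^p\le\int|F|^2V^\theta
&\lessapprox\Big(\int(\mathcal SF)^2\Big)^{1-\theta}\Big(\int V(\mathcal SF)^2\Big)^\theta\\
&\lessapprox\|F\|_p^{p-2}\|\mathcal SF\|_2^{2(1-\theta)}\|\mathcal SF\|_{2+2/n}^{2\theta}.
\end{align*}
Divide by $\|F\|_p^{p-2}$ and raise to the power $p/2$.
\end{proof}

\section{Sharpness: Proof of Proposition~\ref{prop:nec}}\label{sec5}

By \cite[Proposition 1.3(i)]{CGSY}, if \eqref{LS} holds with $\alpha\ge0$, then $\alpha\ge\alpha(p)$. It remains to show that \eqref{LS} fails for $\alpha=0$, and hence for all $\alpha\le0$.

Let $\varepsilon>0$. The Besicovitch construction gives an integer $M$ and numbers $\eta_1,\dots,\eta_M$ such that the sets $\{(s,t):|s-\eta_a-ta|\le2,\ 1\le t\le2\}$, $1\le a\le M$, have union of area at most $\varepsilon M$. Applying the map $(s,t)\mapsto(s/t,1/t)$, we see that the tubes
$$T_a=\{(y,t):|y-(a+t\eta_a)\mathbf e_1|\le1,\ 1/2\le t\le1\}$$
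have union of measure $O(\varepsilon M)$. Let
$$f(x,y)=\sum_{a=1}^M\pm\,e^{i\eta_ay_1/2}e^{-|y-a\mathbf e_1|^2},$$
with independent random signs. Then $\|f\|_p^p\lesssim M$, and the evolution of the $a$-th term has modulus $\gtrsim1$ on $\T^m\times T_a$. By the inequalities of Khintchine and H\"older,
$$\mathbb E\,\|e^{it\Delta}f\|_p^p\gtrsim\int\Big(\sum_a\1_{T_a}\Big)^{p/2}
\gtrsim M^{p/2}(\varepsilon M)^{1-p/2}=\varepsilon^{1-p/2}M.$$
Since $p>2$ and $\varepsilon$ is arbitrary, \eqref{LS} fails for $\alpha=0$. \qed

\end{document}
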